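\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{assumption}{Main Assumption (MA)}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\renewcommand{\d}{{\rm d}}
\newcommand{\dc}{{\rm d^c}}
\newcommand{\ddc}{{\rm dd^c}}
\newcommand{\id}{{\rm id}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\vep}{\varepsilon}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Rc}{\mathcal R}

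\title[Optimal equidistribution for H\'enon-like maps]{The optimal speed of equidistribution of periodic points for H\'enon-like maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the optimal exponential speed of equidistribution of periodic points for H\'enon-like maps whose main dynamical degree exceeds the other ones, in any dimension and for test functions of any H\"older regularity. The exponent is an explicit function of three dynamical degrees. For a map of degree $d$ in dimension two, the error on $\Cc^2$ test functions and the proportion of non-saddle points of period $n$ are both at most $d^{-n/2+o(n)}$. In neither bound can $1/2$ be replaced by a larger constant.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Bedford, Lyubich and Smillie \cite{BLS} showed that the periodic points of a complex H\'enon map are asymptotically distributed like its measure of maximal entropy, and that most of them are saddles. Dinh and Sibony \cite{DS16} extended this to regular polynomial automorphisms of $\C^k$. H\'enon-like maps, which go back to Hubbard and Oberste-Vorth \cite{HO}, are the local and in general transcendental counterparts of these automorphisms. Their periodic points were studied in dimension two by Dujardin \cite{Du}. The higher-dimensional theory was built in \cite{DS06,DNS,BDR}, and Luo and Zhou \cite{LZ} obtained equidistribution in every dimension under a gap condition on the dynamical degrees.

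These theorems give no rate. For rational maps of the sphere, explicit rates were obtained by Favre and Rivera-Letelier \cite{FRL} over number fields and by Gauthier and Vigny \cite{GV} over $\C$. For arithmetic results in higher dimension, see \cite{Yap}. De Th\'elin, Dinh and Kaufmann proved exponential convergence, with an unspecified exponent, for endomorphisms of $\mathbb P^k$ \cite{DDK1} and recently for polynomial H\'enon maps of $\C^2$ \cite{DDK2}. In this paper we determine the best exponent for H\'enon-like maps, in all dimensions.

We first fix some notation; precise definitions are in Section \ref{sec:maps}. Let $p,q\geq1$ and $k=p+q$. Let $f$ be a H\'enon-like map on a product $D=M\times N\subset\C^p\times\C^q$ of bounded convex domains. It has a main dynamical degree $d$, an equilibrium measure $\mu$, and dynamical degrees $d_s^\pm$. Put $\delta_+:=d^+_{p-1}$ and $\delta_-:=d^-_{q-1}$. Our hypothesis is that of \cite{LZ}.

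\begin{assumption}
$d>\max(\delta_+,\delta_-)$.
\end{assumption}

Define
\[
a:=\log\frac d{\delta_+},\qquad b:=\log\frac d{\delta_-},\qquad
\kappa:=\frac{ab}{a+b},\qquad \gamma(\alpha):=\frac12\min(\alpha\kappa,a,b).
\]
Let $P_n$ be the set of fixed points of $f^n$. It has $d^n$ elements, counted with multiplicity. Let $SP_n\subset P_n$ be the set of \emph{saddle} points, by which we mean that $Df^n$ has $p$ eigenvalues of modulus $>1$ and $q$ of modulus $<1$.

\begin{theorem}\label{thm:main}
Let $f$ be a H\'enon-like map satisfying {\rm (MA)}. For all $\alpha>0$ and $\vep>0$ there is $C>0$ with the following properties. For every $n\geq1$,
\begin{equation}\label{eq:count}
0\leq d^n-\#SP_n\leq C d^n e^{-(\kappa-\vep)n}.
\end{equation}
Let $Q_n$ be $SP_n$, or $P_n$ counted with or without multiplicity. Then for every function $\varphi$ of class $\Cc^\alpha$ on $\C^k$,
\begin{equation}\label{eq:speed}
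\Big|d^{-n}\sum_{x\in Q_n}\varphi(x)-\langle\mu,\varphi\rangle\Big|
\leq C\|\varphi\|_{\Cc^\alpha}\,e^{-(\gamma(\alpha)-\vep)n}.
\end{equation}
\end{theorem}

When $k=2$ we have $\delta_\pm=1$. So every H\'enon-like map of degree $d\geq2$ has at most $d^{n/2+o(n)}$ non-saddle points of period $n$, and the error in \eqref{eq:speed} is at most $d^{-\min(\alpha,2)n/4+o(n)}$. Our second result shows that the exponents are optimal.

\begin{theorem}\label{thm:sharp}
{\rm (1)} Let $p,q\geq1$, let $d\geq2$ be both a $p$-th and a $q$-th power of an integer, and let $\vep>0$. There is a H\'enon-like map of main degree $d$, with $\delta_+=d^{1-1/p}$ and $\delta_-=d^{1-1/q}$, with the following property. For every $\alpha>0$ and all large even $n$, the left-hand side of \eqref{eq:speed} is at least $e^{-(\gamma(\alpha)+\vep)n}$ for some $\varphi$ with $\|\varphi\|_{\Cc^\alpha}\leq1$.

{\rm (2)} For every $d\geq3$ there is a H\'enon-like map of degree $d$ on the bidisc which has at least $(d-2)^{\lfloor n/2\rfloor}$ attracting cycles of exact period $n$, for every $n\geq1$.
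\end{theorem}

Thus the formula for $\gamma(\alpha)$ cannot be improved for any $p$, $q$ or $\alpha$. Letting $d\to\infty$ in (2) shows that the constant $1/2$ in the two-dimensional count cannot be lowered. We do not claim that \eqref{eq:count} is optimal when $k>2$. Nor do we remove (MA). Without it there is no positive exponent depending only on $d$ and $\delta_\pm$ (Remark \ref{rem:gap}), and we do not decide whether each individual map still has some exponential rate.

The proof has two parts. In the first, we count the solutions of $f^n(x)-x=z$, for exponentially small $z$, whose orbit has a point around which hyperbolicity fails on a whole nested family of time intervals. We bound the volume of the set of such points by enlarging the interval step by step. At each step, the failure of hyperbolicity controls the only mixed volume that could grow at the full rate $d$. This induction is reminiscent of the use of Yomdin theory in \cite{Bu,BCS}, but its tools are the Chern--Levine--Nirenberg inequality and Ahlfors' length--area argument. Unlike \cite{DS16,LZ}, it uses neither densities of currents nor Pesin theory.

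In the second part we replace the diagonal of $D\times D$ by a smooth closed form and iterate $(f^{-1},f)$, as in \cite{Di,DS06,LZ}. Modulo $\ddc$-exact forms, this map acts as a compact operator; compare Rugh's operators for analytic hyperbolic maps \cite{Ru}. This gives a finite expansion of the periodic point averages, with remainder $e^{-\kappa n+o(n)}$ on $\Cc^2$ functions (Theorem \ref{thm:expansion}). The remainder accounts for the term $\alpha\kappa$ in $\gamma(\alpha)$. The eigenvalues in the expansion account for the terms $a$ and $b$.

Section \ref{sec:maps} contains the volume estimates, and \eqref{eq:count} is proved in Section \ref{sec:count}. We bound the eigenvalues in Section \ref{sec:forms} and finish the proof of Theorem \ref{thm:main} in Section \ref{sec:main}. The theorem of \cite{LZ} is used only at the end, to identify the limit. The examples are in Section \ref{sec:sharp}.

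\section{H\'enon-like maps}\label{sec:maps}

\subsection{Preliminaries}
We assume $0\in D$, write $x=(u,v)\in M\times N$, and put $\omega:=\ddc\|x\|^2$.

\begin{definition}
A \emph{H\'enon-like map} on $D$ is a biholomorphism $f$ between two open subsets of $D$, possibly disconnected, such that its graph $\Gamma$ is closed in $D\times D$ and $\overline\Gamma$ meets neither $(\partial M\times\overline N)\times\overline D$ nor $\overline D\times(\overline M\times\partial N)$.
\end{definition}

Fix $0<t_0<1$ such that the domain of $f$ lies in $t_0M\times N$ and its image lies in $M\times t_0N$. Fix also $t_0<t_1<t_2<t_3<1$. The letters $t<t'<t''$ denote arbitrary numbers in $(t_0,1)$. The roles of $f$ and $f^{-1}$ are symmetric under the exchange of $M$ and $N$.

We recall the facts we need. A current on $D$ is \emph{horizontal} if its support projects to a relatively compact subset of $N$, and similarly on $tD$. The operator $f_*$ acts on such currents and commutes with $\d$. For $0\leq s\leq p$,
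\[
d_s^+:=\limsup_{n\to\infty}\Big(\sup_S\|(f^n)_*S\|_{tD}\Big)^{1/n},
\]
the supremum being over positive closed horizontal currents of bi-dimension $(s,s)$ and mass $1$ on $tD$. This does not depend on $t$ \cite[Lemma 3.5]{DNS}. The degrees $d_s^-$ are those of $f^{-1}$. By \cite[Theorem 1.1]{BDR},
\[
1=d_0^+\leq\dots\leq d_p^+=d=d_q^-\geq\dots\geq d_0^-=1.
\]
By \cite{DS06}, $f^n(M\times\{v\})$ is a ramified covering of $M$ of degree $d^n$ for each $v\in N$. If $\nu_M(u)$ and $\nu_N(v)$ are smooth probability measures with small support near $0$, seen as forms on $D$, then $d^{-2n}(f^n)^*\nu_M\wedge(f^n)_*\nu_N\to\mu$ \cite[Theorem 7.1]{DS06}.

Write $x_i=(u_i,v_i):=f^i(x)$ and $\omega_i:=(f^i)^*\omega$. For $l,m\geq0$, let $X_{l,m}$ be the open set of $x\in D$ such that $x_i$ is defined for $-m\leq i\leq l$. The map $(u_l,v_{-m}):X_{l,m}\to D$ is proper, of degree $d^{l+m}$. Let $X_{l,m}(t)\Subset X_{l,m}$ be the preimage of $tD$. On this set all the $x_i$ lie in $tD$, and those with $-m<i<l$ lie in $t_0D$. Since $\Gamma\cap(\overline{tD}\times\overline{tD})$ is compact, there is $K>0$, \emph{independent of $t$}, such that
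\begin{equation}\label{eq:lip}
\omega_j\leq C_te^{K|i-j|}\omega_i\quad\text{on }X_{l,m}(t),\qquad -m\leq i,j\leq l.
\end{equation}

\begin{lemma}\label{lem:cover}
There is $r_0>0$ such that, for $n=l+m\geq1$, the map $z_{l,m}:=x_l-x_{-m}$ is a ramified covering of degree $d^n$ over $\B(0,2r_0)$. The preimage of this ball lies in $X_{l,m}(t_1)$.
\end{lemma}

\begin{proof}
Consider the maps $(u_l-su_{-m},\,sv_l-v_{-m})$ for $0\leq s\leq1$. We have $su_{-m}\in t_0M$ and $sv_l\in t_0N$. So, for $r_0$ small, the preimages of $\B(0,2r_0)$ all lie in $X_{l,m}(t_1)$. Hence these maps are proper over the ball and have the same degree, which is $d^n$ for $s=0$.
\end{proof}

\subsection{Admissible pairs}
Until the end of Section \ref{sec:main} we assume (MA). Our objects depend on a large integer $n$ and on times such as $l,m$, which are at most $n$. Constants never depend on these integers. We write $A\preceq B$ if for every $\vep>0$ there is $C_\vep$ with $A\leq C_\vep e^{\vep n}B$.

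Let $\beta$ be a smooth closed semi-positive $(1,1)$-form. A smooth function $\chi$ with values in $[0,1]$ is \emph{controlled by $\beta$} if, for some constant $C$,
\[
\d\chi\wedge\dc\chi\leq C\beta\qquad\text{and}\qquad -C\beta\leq\ddc\chi\leq C\beta.
\]
By the Cauchy--Schwarz inequality, a product of two such functions is controlled by $\beta$. We use two kinds of examples, in which $\chi_0$ is a fixed smooth function with values in $[0,1]$.
\begin{itemize}
\item If $\chi_0$ has compact support in $\C^j$ and $h$ is holomorphic, then $\chi_0\circ h$ is controlled by $\ddc\log(1+\|h\|^2)$, hence also by $\ddc\|h\|^2$.
\item If $\chi_0'$ has compact support in $\R$ and $\phi,\psi$ are smooth plurisubharmonic (psh) functions, then $\chi_0(\phi-\psi)$ is controlled by $\ddc[\phi,\psi]$, where
\[
[\phi,\psi]:=\phi+\psi+\log(e^\phi+e^\psi).
\]
Indeed, $\ddc\log(e^\phi+e^\psi)\geq e^{\phi+\psi}(e^\phi+e^\psi)^{-2}\,\d(\phi-\psi)\wedge\dc(\phi-\psi)$.
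\end{itemize}

\begin{definition}
Let $U=(U(t))_{t_0<t<1}$ be an increasing family of open sets in $\C^k$, and let $\beta$ be a form as above on their union. The pair $(U,\beta)$ is \emph{admissible} if for all $t<t'$ there is a function controlled by $\beta$, equal to $1$ on $U(t)$ and compactly supported in $U(t')$. We write $\vol(U,\beta)\preceq A$ if $\int_{U(t)}\beta^k\preceq A$ for every $t$. The constants may depend on $t$ and $t'$.
\end{definition}

The Chern--Levine--Nirenberg inequality takes the following form.

\begin{lemma}\label{lem:cln}
Let $(U,\beta)$ be admissible with $\vol(U,\beta)\preceq A$. If $\phi$ is smooth psh and $|\phi|\leq C_tn$ on each $U(t)$, then $\vol(U,\beta+\ddc\phi)\preceq A$.
\end{lemma}

\begin{proof}
Let $\chi$ be a cut-off function for $t<t'$. By Stokes' formula,
\[
\int_{U(t)}\beta^{k-r}\wedge(\ddc\phi)^r
\leq\int\phi\,\ddc\chi\wedge\beta^{k-r}\wedge(\ddc\phi)^{r-1}
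\leq Cn\int_{U(t')}\beta^{k-r+1}\wedge(\ddc\phi)^{r-1}.
\]
We conclude by induction on $r$.
\end{proof}

For example, $(X_{l,m},(u_l,v_{-m})^*\omega)$ is admissible and has volume $O(d^{l+m})$. Therefore
\begin{equation}\label{eq:total}
\vol\big(X_{l,m},\,\omega_{-m}+\dots+\omega_l\big)\preceq d^{l+m}.
\end{equation}

\subsection{Volume growth of local pieces}
The dynamical degrees are defined using closed currents. We show that they also govern currents which have been cut off. Put $\delta(r):=\delta_+$ for $r<p$ and $\delta(r):=d$ for $r\geq p$.

\begin{lemma}\label{lem:almost}
Fix $t$, $1\leq r\leq k$ and $\lambda>\delta(r)$. There are $j_0\geq1$ and $C>0$ such that every positive current $S$ of bi-dimension $(r,r)$ supported in $M\times\overline{t_0N}$ satisfies
\[
\|(f^{j_0})_*S\|_{tD}\leq\tfrac12\lambda^{j_0}\|S\|_{tD}+C\|\d S\|_{tD}.
\]
\end{lemma}

\begin{proof}
Let $\chi\geq0$ be a test function on $D$ equal to $1$ on $tD$. The form $\Psi:=(f^{j_0})^*(\chi\omega^r)$, extended by zero, is smooth on $D$. Its support meets $M\times\overline{t_0N}$ in a compact subset of $tD$. The left-hand side of the inequality is at most $\langle S,\Psi\rangle$.

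Suppose first that $S$ is defined and closed on $tD$. If $r>p$, then $S=0$: integrating by parts with cut-off functions of $u$ bounds its local mass by a multiple of $\int S\wedge(\ddc\|u\|^2)^r=0$. If $r\leq p$, then $d_r^+<\lambda$. So for $j_0$ large, independently of $S$,
\[
\langle S,\Psi\rangle\leq C\|(f^{j_0-1})_*S\|_{tD}\leq\tfrac14\lambda^{j_0}\|S\|_{tD}.
\]
Fix such a $j_0$. If no constant worked in the lemma, there would be currents $S_i$ with $\|S_i\|_{tD}=1$, $\|\d S_i\|_{tD}\to0$ and $\langle S_i,\Psi\rangle\geq\frac12\lambda^{j_0}$. A weak limit on $tD$ would contradict the closed case.
\end{proof}

\begin{proposition}\label{prop:growth}
Let $(U,\beta)$ be admissible, with $U(t)\subset X_{l,m}(t)$, $\beta\geq\omega_l$ and $\vol(U,\beta)\preceq A$. For $0\leq j\leq n$ put $U^j(t):=U(t)\cap X_{l+j,m}(t)$. Then $(U^j,\beta+\omega_{l+j})$ is admissible, and
\[
I_r(j,t):=\int_{U^j(t)}\beta^{k-r}\wedge\omega_{l+j}^r\preceq\delta(r)^jA,\qquad 0\leq r\leq k.
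\]
In particular, $\vol(U^j,\beta+\omega_{l+j})\preceq d^jA$. The symmetric statement holds for $f^{-1}$.
\end{proposition}

\begin{proof}
Admissibility follows by multiplying the cut-off functions of $U$ by cut-off functions of $u_{l+j}$. We show by induction on $r$ that
\[
I_r(j,t)\leq C\lambda^j\int_{U(t'')}\beta^k\qquad\text{for all }t<t''\text{ and }\lambda>\delta(r).
\]
This is clear for $r=0$. For $r\geq1$, choose $t<t'<t''$ and a cut-off function $\chi$ of $U$ for $t<t'$. Put
\[
S_j:=(f^{l+j})_*(\chi^2\beta^{k-r}),\qquad s_j:=\|S_j\|_{t'D}\geq I_r(j,t).
\]
The current $S_0$ has compact support and $S_{j+1}=f_*S_j$. Thus $\d S_j=(f^{l+j})_*(2\chi\,\d\chi\wedge\beta^{k-r})$. As $\d\chi\wedge\dc\chi\leq C\beta$, the Cauchy--Schwarz inequality gives
\[
\|\d S_j\|_{t'D}\leq C s_j^{1/2}I_{r-1}(j,t')^{1/2}.
\]
For $j\geq1$, Lemma \ref{lem:almost} and the induction hypothesis yield
\[
s_{j+j_0}\leq\tfrac34\lambda^{j_0}s_j+CI_{r-1}(j,t')
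\leq\tfrac34\lambda^{j_0}s_j+C\lambda^j\int_{U(t'')}\beta^k.
\]
For $j\leq j_0$ we have $s_j\leq C\int_{U(t')}\beta^k$ by \eqref{eq:lip}. Iterating the last display gives the result.
\end{proof}

On $X_{l,m}$, define $\sigma_-:=\omega_{-m}+\dots+\omega_0$, $\sigma_+:=\omega_0+\dots+\omega_l$, and
\[
\Theta_{l,m}:=\sum_{0\leq r<p}\sigma_-^{k-r}\wedge\omega_l^r+\sum_{0\leq s<q}\sigma_+^{k-s}\wedge\omega_{-m}^s.
\]
Put also $\theta:=e^{-\min(a,b)}$.

\begin{corollary}\label{cor:small}
We have $\omega\wedge(\omega_l+\omega_{-m})^{k-1}\leq C\Theta_{l,m}$ and
\[
\int_{X_{l,m}(t)}\Theta_{l,m}\preceq d^{l+m}(e^{-al}+e^{-bm}).
\]
Moreover, $\int_{X_{n,0}(t)}\omega^{k-r}\wedge\omega_n^r\preceq d^n\theta^n$ for $r\neq p$.
\end{corollary}

\begin{proof}
If $r+s=k-1$, then $r<p$ or $s<q$; this gives the first inequality. By \eqref{eq:total}, Proposition \ref{prop:growth} applies to $(X_{0,m},\sigma_-)$ with $A=d^m$. So the integral of the first sum in $\Theta_{l,m}$ is $\preceq\delta_+^ld^m$. The second sum is symmetric. Taking $m=0$ gives the last assertion for $r<p$. For $r>p$, use $x_n$ as the variable and exchange $f$ and $f^{-1}$.
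\end{proof}

\section{The number of non-saddle periodic points}\label{sec:count}

In this section we prove \eqref{eq:count}. We first give a finite-time criterion for an almost periodic orbit to be close to a saddle. Then we estimate the volume of the set where it fails.

\subsection{A criterion for hyperbolicity}
For a tangent vector $\xi$ at $x$, put $\xi_i:=Df^i(x)\xi$.

\begin{definition}
Let $l,m\geq1$ and $0<\eta\leq1/9$. A point $x\in X_{l,m}$ is \emph{$(l,m,\eta)$-split} if its tangent space has subspaces $E^u$ and $E^s$, of dimensions $p$ and $q$, such that
\[
\|\xi_i\|\leq\eta\|\xi_l\|\quad(\xi\in E^u,\ -m\leq i\leq0),\qquad
\|\xi_i\|\leq\eta\|\xi_{-m}\|\quad(\xi\in E^s,\ 0\leq i\leq l).
\]
\end{definition}

These inequalities force $E^u\cap E^s=0$. Write any $\xi$ as $\xi^u+\xi^s$ and put $\tau:=\|\xi^u_l\|+\|\xi^s_{-m}\|$. Then $\|\xi_0\|\leq\eta\tau$ and $\|\xi_l\|+\|\xi_{-m}\|\geq(1-\eta)\tau$. So at a split point
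\begin{equation}\label{eq:max}
\|\xi_0\|\leq\tfrac14\max(\|\xi_l\|,\|\xi_{-m}\|)\qquad\text{for every }\xi.
\end{equation}

\begin{lemma}\label{lem:split}
Let $c_0:=100\cdot2^k$. If $\omega_l^p\wedge\omega_{-m}^q\geq c_0\Theta_{l,m}$ at $x$, then $x$ is $(l,m,1/10)$-split.
\end{lemma}

\begin{proof}
Let $\tau_1\geq\dots\geq\tau_k>0$ be the eigenvalues of $\omega_l$ with respect to $\sigma_-$. The ratio of $\sigma_-^{k-r}\wedge\omega_l^r$ to $\sigma_-^k$ lies between $2^{-k}\tau_1\cdots\tau_r$ and $\tau_1\cdots\tau_r$. The hypothesis implies $\sigma_-^q\wedge\omega_l^p\geq c_0\sigma_-^{q+1}\wedge\omega_l^{p-1}$, hence $\tau_p\geq100$. Take for $E^u$ the span of the first $p$ eigenvectors. The construction of $E^s$ is symmetric.
\end{proof}

\begin{lemma}\label{lem:saddle}
Let $y\in P_n$. Suppose that each $y_c$, $0\leq c<n$, is $(l(c),m(c),1/9)$-split for some $l(c),m(c)$. Then $y\in SP_n$.
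\end{lemma}

\begin{proof}
Extend $l(c)$ and $m(c)$ periodically. If $\xi$ is an eigenvector for an eigenvalue of modulus $1$, then $\|\xi_i\|$ is periodic, and \eqref{eq:max} fails where it is maximal. So there is no such eigenvalue.

After shifting time, we may assume that $m(0)$ is the largest of the $m(c)$. Suppose that the contracting subspace of $Df^n(y)$ has dimension $>q$. Then it contains a vector $\xi\neq0$ of $E^u$. As $\xi_i\to0$ when $i\to+\infty$, the maximum of $\|\xi_i\|$ over $i\geq-m(0)$ is attained at some $c$. Since $\xi\in E^u$, we have $c>0$, and so $c-m(c)>-m(0)$. This contradicts \eqref{eq:max} at $y_c$. Hence the contracting subspace has dimension at most $q$. Symmetrically, the expanding one has dimension at most $p$.
\end{proof}

There is $K_0>0$ such that the following holds for $n$ large.
\begin{itemize}
\item[$(*)$] Let $x\in X_{n,0}$ with $\|x_n-x\|\leq e^{-K_0n}$. Then the closed balls of radius $e^{-K_0n}$ about $x_0,\dots,x_n$ lie in $X_{2n,2n}(t_1)$. On them, the first and second derivatives of $f^j$, $|j|\leq2n$, are bounded by $e^{K_0n}$.
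\end{itemize}
Indeed, fix $t\in(t_0,t_1)$. For $n$ large, the pairs $(x_i,x_{i+1})$, $0\leq i<n$, lie in the compact set $\Gamma\cap(\overline{tD}\times\overline{tD})$. So $f$ near $x_i$, and $f^{-1}$ near $x_{i+1}$, are defined with bounded derivatives on balls of a fixed radius. By induction, the orbits in question follow the periodic repetition of $x_0,\dots,x_{n-1}$ with an error growing at most geometrically. This gives $(*)$. In particular,
\begin{equation}\label{eq:shift}
\|x_{j+n}-x_j\|\leq e^{K_0n}\|x_n-x\|\qquad(|j|\leq n).
\end{equation}

We use the inverse function theorem in the following form. If $h$ is holomorphic on $\B(x,r)$, with $\|Dh(x)^{-1}\|\leq A$ and $\|D^2h\|\leq1/(2Ar)$, then $h$ has an inverse branch through $x$ on $\B(h(x),r/(2A))$, whose derivative is bounded by $2A$. Put
\[
\rho:=e^{-10K_0n},\qquad SP_n':=\big\{y\in SP_n:\ \|(Df^n(y)-\id)^{-1}\|\leq2e^{3K_0n}\big\}.
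\]

\begin{lemma}\label{lem:close}
Let $n$ be large and $\|x_n-x\|<\rho$. Suppose that each $x_c$, $0\leq c<n$, is $(l(c),m(c),1/10)$-split for some $l(c),m(c)\leq n$. Then $x$ lies on an inverse branch of $f^n-\id$ over $\B(0,\rho)$ whose value at $0$ belongs to $SP_n'$.
\end{lemma}

\begin{proof}
Suppose $\|\xi_n-\xi_0\|\leq e^{-3K_0n}\|\xi_0\|$. For $|i|\leq n$,
\[
\xi_{i+n}-\xi_i=Df^i(x_n)(\xi_n-\xi_0)+\big(Df^i(x_n)-Df^i(x)\big)\xi_0
\]
has norm at most $\|\xi_0\|$, by $(*)$. Choose $0\leq c<n$ maximizing $\|\xi_c\|$. Then $\|\xi_i\|\leq2\|\xi_c\|$ for $-n\leq i<2n$, and \eqref{eq:max} at $x_c$ gives $\xi=0$. Thus $\|(Df^n(x)-\id)^{-1}\|\leq e^{3K_0n}$.

The inverse function theorem with $r=e^{-5K_0n}$ provides the branch. Its value $y$ at $0$ satisfies $\|y-x\|\leq e^{-6K_0n}$ and the bound in the definition of $SP_n'$. For $0\leq c<n$ and $|i|\leq n$, the maps $Df^i(y_c)$ and $Df^i(x_c)$ differ by at most $e^{-4K_0n}$, while $\|Df^i(x_c)^{-1}\|\leq Ce^{Kn}$ by \eqref{eq:lip}. We may assume $K_0\geq K$. Then $y_c$ is $(l(c),m(c),1/9)$-split, with the same subspaces, and Lemma \ref{lem:saddle} applies.
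\end{proof}

\subsection{Volume of the non-split set}
Fix an integer $J\geq1$, on which the constants may now depend. Put $l:=\lfloor bn/(a+b)\rfloor$ and $m:=n-l$, so that $al$ and $bm$ both equal $\kappa n+O(1)$. For $1\leq j\leq J$ define
\[
l_j:=\lfloor jl/J\rfloor,\qquad m_j:=\lfloor jm/J\rfloor,\qquad X_j:=X_{l_j,m_j},\qquad \Lambda:=(de^{-\kappa})^{n/J}\geq1.
\]
Define $\phi_j$ and $\psi_j$ on $X_j$ by
\[
\omega_{l_j}^p\wedge\omega_{-m_j}^q=e^{\phi_j}\omega^k,\qquad c_0\Theta_{l_j,m_j}=e^{\psi_j}\omega^k.
\]
Both $e^{\phi_j}$ and $e^{\psi_j}$ are positive, and are sums of squared moduli of holomorphic Jacobian determinants. So $\phi_j$ and $\psi_j$ are smooth psh. By \eqref{eq:lip}, they are $O(n)$ on $X_j(t)$. Put
\begin{align*}
U_j(t)&:=X_j(t)\cap\{\phi_i-\psi_i<t\text{ for }1\leq i\leq j\},\\
\beta_j&:=\sum_{i=1}^j\big(\omega_{l_i}+\omega_{-m_i}+\ddc[\phi_i,\psi_i]\big).
\end{align*}
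The pair $(U_j,\beta_j)$ is admissible: multiply cut-off functions of $(u_{l_j},v_{-m_j})$ and of the $\phi_i-\psi_i$. By Lemma \ref{lem:split}, a point of $X_J(t)$ which is not $(l_j,m_j,1/10)$-split for any $j$ belongs to $U_J(t)$.

\begin{proposition}\label{prop:volume}
Let $K':=\max(kK,\log d)$. Then $\vol(U_j,\beta_j)\preceq A_j:=e^{K'n/J}\Lambda^j$ for $1\leq j\leq J$.
\end{proposition}

\begin{proof}
For $j=1$ the volume is $\preceq d^{n/J}$, by \eqref{eq:total} and Lemma \ref{lem:cln}. Assume the result for some $j<J$, and put
\[
V(t):=U_j(t)\cap X_{j+1}(t),\qquad \beta:=\beta_j+\omega_{l_{j+1}}+\omega_{-m_{j+1}}.
\]
By Proposition \ref{prop:growth} applied twice, $(V,\beta)$ is admissible. The form $\beta^k$ is a combination of the terms
\[
\beta_j^{k-r-s}\wedge\omega_{l_{j+1}}^r\wedge\omega_{-m_{j+1}}^s,\qquad r+s\leq k.
\]

Suppose $r<p$. Proposition \ref{prop:growth} for $f^{-1}$ shows that $(U_j\cap X_{l_j,m_{j+1}},\ \beta_j+\omega_{-m_{j+1}})$ is admissible, with volume $\preceq d^{m_{j+1}-m_j}A_j$. Apply the same proposition for $f$ to this pair. The integral of our term over $V(t)$ is then
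\[
\preceq\delta_+^{\,l_{j+1}-l_j}d^{\,m_{j+1}-m_j}A_j\leq C\Lambda A_j=CA_{j+1}.
\]
The case $s<q$ is symmetric.

The only remaining term has $(r,s)=(p,q)$. On $V(t)$, \eqref{eq:lip} and the inequality $\phi_j-\psi_j<1$ give
\[
\omega_{l_{j+1}}^p\wedge\omega_{-m_{j+1}}^q
\leq Ce^{kKn/J}\omega_{l_j}^p\wedge\omega_{-m_j}^q
\leq Ce^{kKn/J}\Theta_{l_j,m_j}.
\]
By Corollary \ref{cor:small}, its integral is $\preceq e^{kKn/J}\Lambda^j\leq A_{j+1}$. This bound does not use the induction hypothesis, which is why the factor $e^{K'n/J}$ does not accumulate.

Thus $\vol(V,\beta)\preceq A_{j+1}$. Lemma \ref{lem:cln} allows us to replace $\beta$ by $\beta_{j+1}$, and $U_{j+1}(t)\subset V(t)$.
\end{proof}

The next proposition implies \eqref{eq:count}.

\begin{proposition}\label{prop:count}
We have $d^n-\#SP_n'\preceq d^ne^{-\kappa n}$.
\end{proposition}

\begin{proof}
For $0\leq c<n$, let $Y_c$ be the set of $x\in X_{n,0}$ with $\|x_n-x\|<\rho$ and $x_c\in U_J(t_1)$. For almost every $z\in\B(0,\rho)$, the equation $x_n-x=z$ has $d^n$ distinct solutions. Lemma \ref{lem:close} applies to those outside $\bigcup Y_c$. It attaches to them distinct points of $SP_n'$, since two inverse branches which meet are equal. Averaging over $z$, we get
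\begin{equation}\label{eq:average}
d^n-\#SP_n'\leq C\rho^{-2k}\sum_{c=0}^{n-1}\int_{Y_c}(f^n-\id)^*\omega^k.
\end{equation}

Put $\rho_1:=e^{-8K_0n}$ and
\[
V(t):=U_J(t)\cap\{\|z_{l,m}\|<t\rho_1\},\qquad
\beta:=\beta_J+\ddc\log(\|z_{l,m}\|^2+\rho_1^2).
\]
Lemma \ref{lem:cln} gives $\vol(U_J,\beta)\preceq A_J$, hence $\vol(V,\beta)\preceq A_J$. Using cut-off functions of $z_{l,m}/\rho_1$, we see that $(V,\beta)$ is admissible. By $(*)$ applied to $x_{-m}$, the map $w:=f^{n-c}-f^{-c}$ is defined on every $V(t)$. A second use of Lemma \ref{lem:cln} gives
\[
\int_{V(t_1)}\big(\ddc\log(\|w\|^2+\rho^2)\big)^k\preceq A_J.
\]
On $\{\|w\|<\rho\}$ the integrand is at least $(2\rho)^{-2k}w^*\omega^k$. Moreover $w\circ f^c=f^n-\id$, and $f^c(Y_c)\subset V(t_1)$ by \eqref{eq:shift}. So the right-hand side of \eqref{eq:average} is $\preceq A_J=e^{K'n/J}d^ne^{-\kappa n}$. As $K'$ does not depend on $J$, and $J$ is arbitrary, the result follows.
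\end{proof}

\section{Action on closed forms}\label{sec:forms}

In this section we let $f$ act separately on the two factors of $D\times D$, and we bound the eigenvalues common to the two actions.

\subsection{The operators}
Write $(x,y)=(u,v,u',v')$ for a point of $D\times D$. Let $\Fc$ be the Banach space of bounded continuous complex forms on $G:=t_2D\times t_2D$ which are supported in $\{v\in\overline{t_1N},\ u'\in\overline{t_1M}\}$. Let $\Zc\subset\Fc$ be the closed subspace of $\d$-closed $(k,k)$-forms. Let $\Ec\subset\Zc$ consist of those equal to $\ddc\Psi$ for some $(k-1,k-1)$-form $\Psi\in\Fc$. We call a form in $\Fc$ \emph{regular} if it is smooth and each of its derivatives is bounded. Define
\[
L_+:=d^{-1}(\id\times f)^*,\qquad L_-:=d^{-1}(f^{-1}\times\id)^*.
\]
The pull-backs have closed support in $G$, and we extend them by zero. The operators $L_\pm$ are bounded on $\Fc$, and commute with each other and with $\partial$ and $\bar\partial$. They preserve $\Zc$, $\Ec$ and regularity.

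For $\Omega\in\Fc$, the same formula defines $L_+L_-\Omega$ on the larger set $t_3D\times t_3D$, with support in $\{v\in\overline{t_0N},\ u'\in\overline{t_0M}\}$. So, if $\nu$ is a smooth radial probability measure on $\C^{2k}$ supported in a small ball, the convolution
\[
R\Omega:=(L_+L_-\Omega)*\nu
\]
is a regular element of $\Fc$. The operator $R$ commutes with $\partial$ and $\bar\partial$, and
\begin{equation}\label{eq:smooth}
\|R\Omega\|_{\Cc^1}\leq C\|\Omega\|_{L^1}.
\end{equation}
In particular, $R$ is compact on $\Zc$. The Newtonian potential of $\delta_0-\nu$ is integrable and supported in the same ball as $\nu$. Thus $\delta_0-\nu$ is the $\ddc$ of an $L^1$ form with small support. Convolving with this form, we obtain for $\Omega\in\Zc$
\begin{equation}\label{eq:homotopy}
L_+L_-\Omega-R\Omega=\ddc\Psi,\qquad \Psi\in\Fc,\quad\|\Psi\|_\infty\leq C\|\Omega\|_\infty.
\end{equation}

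The restriction of $\Omega\in\Zc$ to the diagonal $\Delta$ of $G$ has compact support. For a function $\varphi$ of class $\Cc^2$, put $A_\varphi(\Omega):=\int_\Delta\varphi\,\Omega$. Then
\[
A_\varphi(L_+^lL_-^m\Omega)=d^{-l-m}\int_{X_{l,m}(t_2)}\varphi\cdot(f^{-m},f^l)^*\Omega.
\]

\begin{lemma}\label{lem:decay}
{\rm (1)} If $\Psi\in\Fc$, $\ddc\Psi\in\Zc$ and $n=l+m$, then
\[
|A_\varphi(L_+^lL_-^m\ddc\Psi)|\preceq\|\varphi\|_{\Cc^2}\|\Psi\|_\infty(e^{-al}+e^{-bm}).
\]
{\rm (2)} If $W\in\Fc$ has degree $r\neq p$ in the holomorphic differentials $\d y$, then $\|L_+^nW\|_{L^1}\preceq\theta^{n/2}\|W\|_\infty$. If it has degree $s\neq q$ in the holomorphic differentials $\d x$, the same holds for $L_-$.
\end{lemma}

\begin{proof}
(1) By Stokes' formula, justified by regularization, the quantity to be estimated is $d^{-n}\int\ddc\varphi\wedge(f^{-m},f^l)^*\Psi$. The integrand is bounded by $C\|\varphi\|_{\Cc^2}\|\Psi\|_\infty\,\omega\wedge(\omega_l+\omega_{-m})^{k-1}$. Apply Corollary \ref{cor:small}.

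(2) We may assume that $W$ has bi-degree $(r,r')$ in $y$. By the Cauchy--Schwarz inequality,
\[
\|L_+^nW\|_{L^1}\leq Cd^{-n}\|W\|_\infty
\Big(\int_{X_{n,0}(t_2)}\omega^{k-r}\wedge\omega_n^r\Big)^{1/2}
\Big(\int_{X_{n,0}(t_2)}\omega^{k-r'}\wedge\omega_n^{r'}\Big)^{1/2}.
\]
The first integral is $\preceq d^n\theta^n$ by Corollary \ref{cor:small}, and the second is $\preceq d^n$ by \eqref{eq:total}. The case of $L_-$ is symmetric.
\end{proof}

\subsection{Common eigenvalues}

\begin{proposition}\label{prop:eigen}
Let $B\neq0$ be a continuous linear form on $\Zc$ which vanishes on $\Ec$. If $B\circ L_+=B\circ L_-=\lambda B$, then $\lambda=1$ or $|\lambda|\leq\theta^{1/2}$.
\end{proposition}

\begin{proof}
Assume $|\lambda|>\theta^{1/2}$. By \eqref{eq:homotopy}, we have $B=\lambda^{-2}B\circ R$.

\medskip\noindent\textit{Step 1: $B(\d W)=0$ for every regular $\bar\partial$-closed $(k-1,k)$-form $W$.}
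For any such form, $\d W\in\Zc$ and \eqref{eq:smooth} gives
\[
|B(\d W)|=|\lambda|^{-2}|B(\d RW)|\leq C\|W\|_{L^1}.
\]
The components of $W$ of given degree $r$ in $\d y$ are themselves $\bar\partial$-closed, so we may assume that there is only one. If $r\neq p$, Lemma \ref{lem:decay} gives
\[
|\lambda^nB(\d W)|=|B(\d L_+^nW)|\preceq\theta^{n/2},
\]
hence $B(\d W)=0$. If $r=p$, the degree in $\d x$ is $q-1$, and we use $L_-$ instead. Since $L_\pm$ are real operators, the same proof works for $\partial$-closed $(k,k-1)$-forms.

\medskip\noindent\textit{Step 2: deformation to a plane.}
Let $\Omega\in\Zc$ be regular, extended by zero in the variables $v,u'$. For $s\geq0$ put
\[
h_s(u,v,u',v'):=(e^{-s}u,e^sv,e^su',e^{-s}v'),\qquad \Omega_s:=h_s^*\Omega.
\]
These are regular elements of $\Zc$, by the convexity of $M$ and $N$. Let $Y$ be the holomorphic vector field generating $h_s$. Cartan's formula gives
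\[
\frac{\partial\Omega_s}{\partial s}=\d(\iota_Y\Omega_s)+\d(\iota_{\overline Y}\Omega_s).
\]
The form $\iota_Y\Omega_s$ is $\bar\partial$-closed and $\iota_{\overline Y}\Omega_s$ is $\partial$-closed. By Step 1, $B(\Omega_s)$ is constant.

A component of $\Omega_s$ containing $j$ of the differentials $\d u,\d\bar u,\d v',\d\bar v'$ has $L^1$ norm $O(e^{-2js})$. So, as $s\to\infty$, the forms $\Omega_s$ have bounded mass and converge weakly to
\[
I(\Omega)\,[v=0,u'=0],\qquad\text{where } I(\Omega):=\int_{\{u=0,\,v'=0\}}\Omega.
\]
Hence $R\Omega_s$ converges pointwise to $I(\Omega)$ times a fixed form, and uniformly by \eqref{eq:smooth}. It follows that $B(\Omega)=cI(\Omega)$ for all regular $\Omega\in\Zc$, with a constant $c$. We have $c\neq0$, because $B\circ R\neq0$.

Finally, take $\Omega=\nu_N(v)\wedge\nu_M(u')$. Since $f(M\times\{0\})$ has degree $d$ over $M$, we have $I(L_+\Omega)=I(\Omega)=1$. Therefore $\lambda=1$.
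\end{proof}

\section{Proof of the main theorem}\label{sec:main}

Let $\mu_n:=d^{-n}\sum_{x\in P_n}\delta_x$, with multiplicities. We first compare $\mu_n$ with a smooth average, and then apply the previous section to that average.

\subsection{Smoothing the diagonal}
Let $\nu_0$ be a smooth radial probability measure with compact support in $\B(0,r_0)\subset\C^k$. Let $\Omega_0$ be $d^{-2}$ times its pull-back by the map $(x,y)\mapsto f(y)-f^{-1}(x)$. As in Lemma \ref{lem:cover}, $f(y)$ and $f^{-1}(x)$ lie in $t_1D$ on the support of this form. So it extends by zero to an element of $\Zc$.

\begin{proposition}\label{prop:compare}
For $l,m\geq1$ and $n=l+m$, we have
\[
\big|\langle\mu_n,\varphi\rangle-A_\varphi(L_+^{l-1}L_-^{m-1}\Omega_0)\big|
\preceq\|\varphi\|_{\Cc^2}(e^{-al}+e^{-bm}).
\]
\end{proposition}

\begin{proof}
Assume that $\varphi$ is real, $\|\varphi\|_{\Cc^2}\leq1$ and $n$ is large. On $\B(0,2r_0)$, define
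\[
\Phi:=d^{-n}(z_{l,m})_*\varphi,\qquad T:=d^{-n}(z_{l,m})_*\omega.
\]
The function $\Phi$ is continuous, and the two quantities to be compared are $\Phi(0)$ and $\int\Phi\,\d\nu_0$. The current $T$ is positive closed and $-CT\leq\ddc\Phi\leq CT$. As $z_{l,m}^*\omega\leq2(\omega_l+\omega_{-m})$, Corollary \ref{cor:small} gives $\|T\|\preceq e^{-al}+e^{-bm}$.

Put $\rho':=e^{-(11K_0+\kappa)n}$, and let $\overline\Phi(r)$ be the mean of $\Phi$ on the sphere of radius $r$. By Jensen's formula and the monotonicity of the Lelong ratios of $T$, for $\rho'\leq r\leq r_0$,
\[
|\overline\Phi(r)-\overline\Phi(\rho')|
\leq C\int_{\rho'}^{r_0}\frac{\|T\|_{\B(0,s)}}{s^{2k-2}}\,\frac{\d s}s
\leq Cn\|T\|.
\]

At $y\in SP_n'$ we have $Dz_{l,m}(y)=Df^{-m}(y)(Df^n(y)-\id)$, whose inverse has norm at most $2e^{4K_0n}$. The inverse function theorem with $r=e^{-6K_0n}$ gives an inverse branch of $z_{l,m}$ through $y$ over $\overline\B(0,\rho')$. It stays within $e^{-\kappa n}$ of $y$. These branches are disjoint, so they account for all but $d^n-\#SP_n'$ points of each fibre. By Proposition \ref{prop:count},
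\[
|\Phi(z)-\Phi(0)|\preceq e^{-\kappa n}\qquad\text{for }\|z\|\leq\rho'.
\]
Since $\nu_0$ is radial and $\kappa n\geq\min(al,bm)$, the two estimates give the result.
\end{proof}

\subsection{An asymptotic expansion}

\begin{theorem}\label{thm:expansion}
For every $0<\vep<\kappa$ there are a finite set $\Sigma\subset\{1\}\cup\{0<|\lambda|\leq\theta^{1/2}\}$, an integer $e_0\geq1$ and $C>0$ with the following property. For every $\varphi$ of class $\Cc^2$ there are polynomials $F_\lambda$ of degree $<e_0$ such that
\[
\Big|\langle\mu_n,\varphi\rangle-\sum_{\lambda\in\Sigma}F_\lambda(n)\lambda^n\Big|
\leq C\|\varphi\|_{\Cc^2}e^{-(\kappa-\vep)n},\qquad n\geq2.
\]
\end{theorem}

\begin{proof}
Assume $\|\varphi\|_{\Cc^2}\leq1$. Choose $l_0,m_0\geq1$ such that $\min(al_0,bm_0)>(\kappa-\vep)n_0$, where $n_0:=l_0+m_0$. On $\Zc$, consider
\[
L:=L_+^{l_0}L_-^{m_0},\qquad H:=RL_+^{l_0-1}L_-^{m_0-1}.
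\]
The operator $H$ is compact. Choose $\tau$ with $e^{-\min(al_0,bm_0)}<\tau<e^{-(\kappa-\vep)n_0}$ which is not the modulus of an eigenvalue of $H$. Let $\Pi$ be the spectral projector of the adjoint $H^*$ for the eigenvalues of modulus $>\tau$. It has finite rank. We use the following elementary fact twice: a finite sum $\sum F_\zeta(j)\zeta^j$, with polynomials $F_\zeta$ and $|\zeta|>\tau$, vanishes identically if it is $O(\tau^j)$.

\medskip\noindent\textit{Step 1: reduction to finite dimension.}
Put $B_j:=A_\varphi\circ L^j\in\Zc^*$ and $E_j:=B_{j+1}-H^*B_j$. By \eqref{eq:homotopy} and Lemma \ref{lem:decay}(1), $\|E_j\|\leq C\tau^j$. Define
\[
B:=\Pi B_0+\sum_{j\geq0}(H^*)^{-j-1}\Pi E_j,
\]
the inverse being taken on the range of $\Pi$. This inverse has spectral radius $<1/\tau$, and $H^*$ has spectral radius $<\tau$ on $\ker\Pi$. Hence the series converges and
\begin{equation}\label{eq:approx}
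\|B_j-(H^*)^jB\|\leq C\tau^j.
\end{equation}
If $\Omega\in\Ec$, then $B_j(\Omega)=O(\tau^j)$ by Lemma \ref{lem:decay}(1). So $B(H^j\Omega)=O(\tau^j)$, and the fact above gives $B(\Omega)=0$.

Thus $B$ belongs to the finite-dimensional space $\Rc:=\Ec^\perp\cap{\rm ran}\,\Pi$, which does not depend on $\varphi$. The annihilator $\Ec^\perp$ is invariant under $L_\pm^*$, and $H^*=L^*$ on it. So $\Rc$ is the sum of the generalized eigenspaces of $L^*|_{\Ec^\perp}$ for the eigenvalues of modulus $>\tau$. Hence $L_+^*$ and $L_-^*$ act on $\Rc$ as commuting invertible operators.

\medskip\noindent\textit{Step 2: only common eigenvalues occur.}
Put $c(r,s):=B(L_+^rL_-^s\Omega_0)$. For fixed $r,s\geq0$, \eqref{eq:approx} and Proposition \ref{prop:compare} give
\begin{equation}\label{eq:c}
c(r+jl_0,s+jm_0)=\langle\mu_{r+s+2+jn_0},\varphi\rangle+O(\tau^j).
\end{equation}
The main term on the right is the same for $(r+1,s)$ and $(r,s+1)$. Applying the fact above to the difference, we get $c(r+1,s)=c(r,s+1)$. So $c(r,s)=c(r+s,0)$, and \eqref{eq:c} with $s=0$ and $0\leq r<n_0$ yields
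\[
\langle\mu_n,\varphi\rangle=c(n-2,0)+O(e^{-(\kappa-\vep)n}),
\]
uniformly in $\varphi$.

Decomposing $\Rc$ into joint generalized eigenspaces, we write
\[
c(r,s)=\sum F_{\lambda,\lambda'}(r,s)\lambda^r\lambda'^s
\]
with polynomials of degree $<e_0:=1+\dim\Rc$. By linear independence of exponentials, $\lambda F_{\lambda,\lambda'}(r+1,s)=\lambda'F_{\lambda,\lambda'}(r,s+1)$. Comparing the terms of top degree, we find $\lambda=\lambda'$ whenever $F_{\lambda,\lambda'}\neq0$. Each joint generalized eigenspace contains a joint eigenvector. So Proposition \ref{prop:eigen} gives $\lambda=1$ or $|\lambda|\leq\theta^{1/2}$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
Since $2\kappa\geq\min(a,b)$, we have $\gamma(\alpha)=\gamma(2)$ for $\alpha\geq2$. So we may assume $\alpha\leq2$. As $\gamma(\alpha)\leq\kappa$, \eqref{eq:count} reduces \eqref{eq:speed} to the corresponding bound for $\mu_n-\mu$. By \cite[Theorem 1.1]{LZ}, under (MA) the measures $d^{-n}\sum_{P_n}\delta_x$ converge to $\mu$. Multiplicities do not matter, by \eqref{eq:count}, so $\mu_n\to\mu$.

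Let $\mathsf S$ be the shift $n\mapsto n+1$ on sequences, and put
\[
(\eta_n):=\prod_{\lambda\in\Sigma\cup\{1\}}(\mathsf S-\lambda)^{e_0}\,(\mu_n-\mu).
\]
The measures $\eta_n$ have bounded total variation. By Theorem \ref{thm:expansion}, their norm on $\Cc^2$ is $O(r_n^2)$, where $r_n:=e^{-(\kappa-\vep)n/2}$. Let $\|\varphi\|_{\Cc^\alpha}\leq1$. Convolution with a radial kernel at scale $r_n$ gives a function of $\Cc^2$ norm $O(r_n^{\alpha-2})$, at uniform distance $O(r_n^\alpha)$ from $\varphi$. Hence $\langle\eta_n,\varphi\rangle=O(r_n^\alpha)$.

We now remove the factors one at a time. Fix $\zeta$ with
\[
\max\big(e^{-\alpha(\kappa-\vep)/2},\theta^{1/2}\big)<\zeta<1.
\]
Let $(w_n)$ be a sequence with $w_n\to0$ and $w_{n+1}-\lambda w_n=O(\zeta^n)$. If $\lambda=1$, summing from $n$ to infinity gives $w_n=O(\zeta^n)$. If $|\lambda|\leq\theta^{1/2}$, solving the recursion from the first term gives the same bound. All the sequences that occur are bounded uniformly in $\varphi$, so the constants are uniform. We obtain $\langle\mu_n-\mu,\varphi\rangle=O(\zeta^n)$. For $\vep$ small, $\zeta$ can be taken arbitrarily close to $e^{-\gamma(\alpha)}$.
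\end{proof}

\section{Optimality of the exponents}\label{sec:sharp}

\subsection{Affine horseshoes}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(1)]
Put $A:=d^{1/p}$. The rectangle $\Delta_A:=\{|{\rm Re}\,z|<\sqrt A,\ |{\rm Im}\,z|<1\}$ is tiled by $A$ translates of $\sqrt{-1}A^{-1/2}\Delta_A$, whose centres sum to $0$. Fix $\tau<1$ close to $1$, and put $M:=\Delta_A^p$ and $\lambda:=\sqrt{-1}\,\tau A^{-1/2}$. Shrinking the tiles and taking products, we get $d$ contractions $g_j(u)=\lambda u+c_j$ of $M$. Their images are disjoint and relatively compact, and $\sum c_j=0$. In the same way, starting from $d^{1/q}$, we get $N\subset\C^q$ and $d$ contractions $h_j(v)=\lambda'v+c_j'$, with $|\lambda'|=\tau d^{-1/(2q)}$. Define
\[
f(g_j(u),v):=(u,h_j(v)).
\]
This is a H\'enon-like map of main degree $d$, and all its periodic points are saddles. The measure $\mu$ is the law of
\[
\Big(\sum_{i\geq0}\lambda^ic_{j_i},\ \sum_{i\geq0}\lambda'^ic'_{j_{-1-i}}\Big),
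\]
where the symbols $j_i$, $i\in\mathbb Z$, are independent and uniformly distributed.

\medskip\noindent\textit{Step 1: the degrees.}
The map $f$ acts on each coordinate of $u$ by the same piecewise affine map $g$ of degree $A$. Let $m_n$ be the pull-back by $g^n$ of the area measure of $\Delta_A$, divided by $A^n$. It gives mass $O(r^c)$ to discs of radius $r$, uniformly in $n$, where $c=\log A/\log|\lambda|^{-1}$. So its logarithmic potential is locally bounded, uniformly in $n$.

Let $S$ be positive closed horizontal of bi-dimension $(p-1,p-1)$ and mass $1$ on $tD$. By integration by parts, $\|(f^n)_*S\|_{tD}$ is at most a constant times the mass of its projection to $t'M$. The latter is bounded by $CA^{n(p-1)}$ times a sum of $p$ integrals over $t_0M$. Each is the integral of the projection of $S$ against the product of the measures $m_n$ in $p-1$ of the coordinates. These integrals are bounded, by the Chern--Levine--Nirenberg inequality. So $\delta_+\leq A^{p-1}$.

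Conversely, set $v=0$ and set one coordinate of $u$ equal to a fixed point of $g$. The image of this plane by $f^n$ consists of $A^{n(p-1)}$ parallel copies of it. Thus $\delta_+=d^{1-1/p}$, and likewise $\delta_-=d^{1-1/q}$. It follows that
\[
|\lambda|=\tau e^{-a/2},\qquad|\lambda'|=\tau e^{-b/2},\qquad\kappa=\frac{\log d}k.
\]

\noindent\textit{Step 2: the terms $a$ and $b$.}
Let $\varphi$ be a test function equal to $\|u\|^2$ on $D$. The periodic point with symbols $j_0,\dots,j_{n-1}$ has $u=(1-\lambda^n)^{-1}\sum_{i<n}\lambda^ic_{j_i}$. Since $\sum c_j=0$,
\begin{equation}\label{eq:variance}
\frac{\langle\mu_n,\varphi\rangle}{\langle\mu,\varphi\rangle}
=\frac{1-|\lambda|^{2n}}{|1-\lambda^n|^2}=1+2\,{\rm Re}\,\lambda^n+O(|\lambda|^{2n}).
\end{equation}
For large even $n$, the error is comparable to $\tau^ne^{-an/2}$. Using $\|v\|^2$ gives $\tau^ne^{-bn/2}$. For $\tau$ close to $1$, this settles the case $\gamma(\alpha)=\min(a,b)/2$.

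\medskip\noindent\textit{Step 3: the term $\alpha\kappa$.}
In the remaining case, $\gamma(\alpha)=\alpha\kappa/2$ and $\alpha\leq2$. The measure $\mu$ is a product of two self-similar measures, so $\mu(\B(x,r))\leq Cr^s$ with
\[
s:=\frac{\log d}{\log|\lambda|^{-1}}+\frac{\log d}{\log|\lambda'|^{-1}}.
\]
Take $r:=c'd^{-n/s}$, with $c'$ so small that the $3r$-neighbourhood of $P_n$ has measure at most $1/2$. Smooth, at scale $r$, the indicator function of the complement of the $2r$-neighbourhood, and multiply it by $r^\alpha$. The resulting function has bounded $\Cc^\alpha$ norm, vanishes on $P_n$, and has integral at least $r^\alpha/2$. Now $r^\alpha$ is comparable to $e^{-\alpha\kappa kn/s}$, and $s\to2k$ as $\tau\to1$. This completes the proof.
\end{proof}

\begin{remark}\label{rem:gap}
Start from the example above with $p=q=1$ and $d=2$. Add two expanding coordinates $w_1,w_2$ in the unit disc, on which $g_j$ acts by $(\tau w_1+\eta c_j,\ w_2/2)$, with $\eta>0$ small. The plane $\{w_2=0,v=0\}$ shows that $\delta_+=d=2$, while $\delta_-=1$. By the computation \eqref{eq:variance}, the error for $|w_1|^2$ is comparable to $\tau^n$, and $\tau<1$ is arbitrary. So when (MA) fails, no positive exponent depending only on $d$ and $\delta_\pm$ is valid.
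\end{remark}

\subsection{Exponentially many attracting cycles}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(2)]
Let $M=N$ be the unit disc. Choose distinct points $c_0,\dots,c_{d-2}\in M$ and a small $\lambda>0$, and put $g_j(u):=\lambda u+c_j$. Define $f$ by
\begin{align*}
f(g_j(u),v)&:=(u,g_j(v))&&\text{for }|u|<1,\ 1\leq j\leq d-2,\\
f(g_0(w),v)&:=(w^2+v,\ g_0(w/2))&&\text{for }|w^2+v|<1.
\end{align*}
Each branch is injective. The domain of the $j$-th branch lies in $\{|u-c_j|<2\lambda\}$ and its image lies in $\{|v-c_j|<2\lambda\}$. So for $\lambda$ small, $f$ is H\'enon-like, of main degree $(d-2)+2=d$.

Let $j_1\dots j_{n-1}$ be a palindrome in the letters $1,\dots,d-2$, and put $s:=g_{j_1}\circ\dots\circ g_{j_{n-1}}(c_0)$. Then $f(c_0,s)=(s,c_0)$, and
\[
f^{n-1}(s,c_0)=\big(c_0,\ g_{j_{n-1}}\circ\dots\circ g_{j_1}(c_0)\big)=(c_0,s).
\]
This orbit uses the quadratic branch exactly once in $n$ steps. So its exact period is $n$, and different palindromes give different cycles. The differential of $f^n$ at $(c_0,s)$ is
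\[
\begin{pmatrix}\lambda^{1-n}&0\\0&\lambda^{n-1}\end{pmatrix}
\begin{pmatrix}0&1\\1/2&0\end{pmatrix},
\]
whose eigenvalues are $\pm1/\sqrt2$. Hence the cycle is attracting. There are $(d-2)^{\lfloor n/2\rfloor}$ palindromes of length $n-1$.
\end{proof}

\end{document}
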